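\documentclass[12pt]{amsart}

\usepackage{fullpage}
\usepackage{amssymb}
\usepackage{microtype}
\usepackage{hyperref}

\title{Leading terms and Milnor K-theory}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{12G99, 12J10, 19D45}
\keywords{Milnor K-theory, reconstruction of fields, algebraic dependence, valuations}

\newcommand{\KM}{\operatorname{K}^\mathrm{M}}
\newcommand{\Zbb}{\mathbb{Z}}
\newcommand{\Qbb}{\mathbb{Q}}
\newcommand{\Fbb}{\mathbb{F}}
\newcommand{\Pbb}{\mathbb{P}}
\newcommand{\Kcal}{\mathcal{K}}
\newcommand{\Ucal}{\mathcal{U}}
\newcommand{\smin}{\smallsetminus}
\newcommand{\trdeg}{\operatorname{trdeg}}
\newcommand{\Aut}{\operatorname{Aut}}
\renewcommand{\bar}{\overline}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\phi}{\varphi}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
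\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem*{maintheorem*}{Main Theorem}
\numberwithin{equation}{section}

\begin{document}

\begin{abstract}
  We give a short, elementary proof of Topaz's theorem that rational Milnor K-theory determines a field up to purely inseparable extensions.
  The proof lowers the required absolute transcendence degree from five to two, which is optimal.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The Milnor K-ring $\KM_{*}(K)$ of a field $K$ is the graded ring generated by the group $K^{\times}$ in degree one, subject to the Steinberg relations
\[ \{x,1-x\} = 0, \qquad x \in K \smin \{0,1\}. \]
The addition of $K$ enters only through these relations.
Topaz~\cite{Topaz} proved that it can nevertheless be recovered, even from $\Qbb \otimes \KM_{*}(K)$, when the absolute transcendence degree of $K$ is at least $5$.
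We give a direct proof of his theorem, in the following stronger form.

\begin{maintheorem*}
  The $\Qbb$-algebra $\Qbb \otimes \KM_{*}(K)$ determines the perfect closure of $K$, for every field $K$ of absolute transcendence degree at least $2$.
\end{maintheorem*}

Theorem~\ref{theorem:absolute} says more precisely that every graded isomorphism of these algebras comes, after rescaling by some $r \in \Qbb^{\times}$, from an isomorphism of perfect closures which is unique up to Frobenius.
Theorem~\ref{theorem:relative} is the relative version.
They contain Theorems 5.4 and 5.3 of~\cite{Topaz}, respectively.
The bound $2$ cannot be lowered.
Indeed, $\KM_{2}(\Fbb_{p}(t))$ is torsion by Milnor's exact sequence~\cite[Theorem 2.3]{Milnor}, so the algebra $\Qbb \otimes \KM_{*}(\Fbb_{p}(t))$ is the same for all primes $p$.

The proof in~\cite{Topaz} rests on two deep results.
The theorem on alternating pairs produces valuations of $K$, and from these one obtains the lattice of relatively algebraically closed subfields.
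The theorem of Evans--Hrushovski~\cite{EH1,EH2} and Gismatullin~\cite{Gismatullin}, which relies on the group configuration, then recovers the field from this lattice.
We use neither result, and we do not construct the lattice.
Our tools are the extension of valuations, the tame symbol and linear algebra.

The heart of the argument is Theorem~\ref{theorem:rigidity}.
Consider a multiplicative map $\psi$, with values in a field modulo its constants, such that $\psi(1+y)$ is always algebraic over $\psi(y)$.
At a suitable place, $\psi(1+y)$ has an expansion $1 + c \cdot \psi(y)^{r} + \cdots$.
Now apply $\psi$ to the identity
\begin{equation}\label{equation:identity}
  (1+y) \cdot \Bigl(1 + \frac{xy}{1+y}\Bigr) = 1 + (1+x)y
\end{equation}
and compare the coefficients of $\psi(y)^{r}$.
The result is a linear relation
\[ c_{1} + c_{2} \cdot \psi(x)^{r} = c_{3} \cdot \psi(1+x)^{r} \]
with constant coefficients.
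Thus $\psi^{r}$ preserves collinearity, and so it comes from a field embedding.

The plan of showing that a power of $\psi$ preserves lines is due to Bogomolov--Tschinkel~\cite{BT}, who worked in characteristic zero under a primitivity hypothesis satisfied by function fields.
Identity~\eqref{equation:identity} is a rewriting of the incidence $(1+z)-(1+y) = z-y$ that they use, with $z = (1+x)y$.
Cadoret--Pirutka~\cite{CP} treated function fields over perfect fields by refining a differential argument of Rovinsky.
The preprint~\cite{OpenAI} applies derivations to the same incidence for $\KM_{*}/p$ of function fields in characteristic $p$.
Like that preprint, we propagate the exponent along independent pairs, and we obtain surjectivity by applying the argument to the inverse map.
Our contribution is to analyze the incidence by leading terms.
Derivations vanish on a perfect field of characteristic $p$, whereas leading terms work in the same way in every characteristic and need no finiteness assumption.

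\section{Notation and preliminaries}

\subsection{Rational Milnor K-theory}

For a subgroup $T$ of $K^{\times}$, put
\[ \Kcal_{*}(K|T) := \Qbb \otimes (\KM_{*}(K)/\langle T \rangle), \qquad \Kcal_{K|T} := \Kcal_{1}(K|T) = \Qbb \otimes (K^{\times}/T). \]
Following~\cite{Topaz}, we write these groups additively, drop $T$ when it is trivial, and abbreviate $T = k^{\times}$ to $k$.
Every element of $\Kcal_{K|T}$ is a rational multiple of the class of an element of $K^{\times}$.
The class of $-1$ is zero, so $\{x,1+x\} = 0$ for $x \neq 0,-1$.
The usual identity $\{x,-x\} = 0$ likewise gives $\{a,a\} = 0$ for all $a \in \Kcal_{K|T}$.

Isomorphisms between these algebras are taken to be graded.
Nothing is lost by this: the elements of positive degree span the ideal $I$ of all nilpotent elements, so the abstract algebra determines the graded algebra $\bigoplus_{n} I^{n}/I^{n+1} \cong \Kcal_{*}(K|T)$.

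We denote the perfect closure of $K$ by $K^{i}$, and identify $\Kcal_{K} = \Kcal_{K^{i}}$ and $\Kcal_{K|k} = \Kcal_{K^{i}|k^{i}}$.
A \emph{power of Frobenius} is a map $x \mapsto x^{p^{n}}$ on $K^{i}$, with $n \in \Zbb$ and $p$ the characteristic exponent.

\subsection{Elements modulo constants}

Let $C \subset \Omega$ be algebraically closed fields, and put
\[ \Pbb := \Omega^{\times}/C^{\times}. \]
This is a projective space over $C$, and multiplication by any of its points preserves lines.
It is also a uniquely divisible group, so $X^{r}$ makes sense for $X \in \Pbb$ and $r \in \Qbb$.
We view the points of $\Pbb$ as cosets $[a] = C^{\times} \cdot a \subset \Omega$.

For $X = [a]$, let $E_{X}$ be the algebraic closure of $C(a)$ in $\Omega$.
It contains every $X^{r}$.
We call $X,Y \in \Pbb$ \emph{independent} if their representatives are algebraically independent over $C$.
This means that $X,Y \neq 1$ and $E_{X} \neq E_{Y}$, and it implies $E_{X} \cap E_{Y} = C$.

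\subsection{Valuations}

Valuations of $\Omega$ and of the fields $E_{X}$ will be $\Qbb$-valued and trivial on $C$.
A valuation $w$ of $\Omega$ thus gives a homomorphism $w : \Pbb \to \Qbb$.
We write $X \approx Y$ if the coset $X/Y$ contains a principal unit of $w$, that is, an element $1+\epsilon$ with $w(\epsilon) > 0$.
A coset contains at most one principal unit.
The equivalence relation $\approx$ respects products.
It also respects rational powers, because any root of a principal unit has its residue in $C$.

\begin{fact}\label{fact:valuations}
  Let $X,Y,Z \in \Pbb$.
  \begin{enumerate}
    \item If $Y \not\subset E_{X}$, then $E_{Y}$ has a valuation taking the value $1$ on $Y$, and every valuation of $E_{Y}$ extends to a valuation of $\Omega$ which is trivial on $E_{X}$.
    \item If $w$ is trivial on $E_{X}$, then $E_{X}$ embeds in the residue field of $w$. In particular, $\approx$ is equality on $E_{X}^{\times}/C^{\times}$.
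    \item If $w(Y) \neq 0$ and $Z \subset E_{Y}$, then $Z \approx Y^{a}$ for $a = w(Z)/w(Y)$.
  \end{enumerate}
\end{fact}
\begin{proof}
  A $\Qbb$-valued valuation has a $\Qbb$-valued prolongation to any algebraic extension.
  For the first claim of (1), prolong the $t$-adic valuation of $C(t)$, where $t \in Y$.
  For the second, choose a transcendence base of $\Omega|E_{Y}$, containing a representative of $X$ if $X \neq 1$, and prolong the corresponding Gauss extension.
  Claim (2) is clear.
  In (3), $w$ is nontrivial on $E_{Y}$ and $\trdeg(E_{Y}|C) = 1$, so the residue field of $E_{Y}$ is $C$.
  The coset $Z/Y^{a} \subset E_{Y}$ has value $0$, so it contains an element with residue $1$.
\end{proof}

\subsection{Vanishing symbols}\label{subsection:symbols}

To a relatively algebraically closed extension $K|k$ we attach the algebraic closures $\Omega = \bar K$ and $C = \bar k$.
For $T \subset k^{\times}$, the map $x \mapsto [x]$ extends to a homomorphism
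\[ \pi : \Kcal_{K|T} \to \Pbb. \]
It is injective if $T = k^{\times}$, and its kernel is $\Kcal_{k}$ if $T$ is trivial.
For a valuation $w$ of $\Omega$, we write $w(a) := w(\pi(a))$, and we let $\Ucal_{w}^{1} \subset \Kcal_{K|T}$ be the span of the principal units lying in $K$.
The next lemma is a standard use of the tame symbol; compare~\cite[Lemma 4.3]{Topaz}.

\begin{lemma}\label{lemma:symbols}
  Let $a,b \in \Kcal_{K|T}$ satisfy $\{a,b\} = 0$.
  \begin{enumerate}
    \item If $w(a) = 0$ and $w(b) \neq 0$, then $a \in \Ucal_{w}^{1}$.
    \item If $a \neq 0$, then $\pi(b) \subset E_{\pi(a)}$.
  \end{enumerate}
\end{lemma}
\begin{proof}
  Consider the bilinear map $(a,b) \mapsto w(b) \cdot a - w(a) \cdot b$ with values in $\Kcal_{K|T}/\Ucal_{w}^{1}$.
  If $x + y = 1$, then either $w(x) = w(y) = 0$, or one of $x$, $y$, $-x/y$ is a principal unit.
  In each case the map vanishes at $(x,y)$.
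  Hence it factors through $\Kcal_{2}(K|T)$, which gives (1).

  If (2) fails, use Fact~\ref{fact:valuations}(1) to choose $w$ trivial on $E_{\pi(a)}$ with $w(b) = 1$.
  By (1), some nonzero multiple of $a$ is the class of a principal unit $u$.
  Then $u \in E_{\pi(a)}$, so $u = 1$ by Fact~\ref{fact:valuations}(2).
  This contradicts $a \neq 0$.
\end{proof}

\section{The local theory}

Let $F$ be any field.
We call a homomorphism $\psi : F^{\times} \to \Pbb$ \emph{admissible} if it has the following properties:
\begin{enumerate}
  \item[(A1)] Its kernel is $F_{0}^{\times}$ for some subfield $F_{0}$ of $F$.
  \item[(A2)] For all $x \in F \smin F_{0}$, one has $\psi(1+x) \subset E_{\psi(x)}$.
  \item[(A3)] Its image contains two independent points.
  \item[(A4)] For some $x \in F \smin F_{0}$, the point $\psi(1+x)$ is not a rational power of $\psi(x)$.
\end{enumerate}
This section and the next prove the following result.

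\begin{theorem}\label{theorem:rigidity}
  If $\psi$ is admissible, then there exist $r \in \Qbb^{\times}$ and a field embedding $\Phi : F \to \Omega$ such that $[\Phi(x)] = \psi(x)^{r}$ for all $x \in F^{\times}$.
  The embedding $\Phi$ is determined by $\psi$ and $r$.
\end{theorem}

Fix an admissible $\psi$.
For $x,y \in F^{\times}$, we write $E_{x} := E_{\psi(x)}$, and we call $x,y$ independent if $\psi(x),\psi(y)$ are.
Let $x \in F \smin F_{0}$.
By (A1), the points $1$, $\psi(x)$, $\psi(1+x)$ are distinct, so $E_{1+x} = E_{x}$ by (A2).
By (A3), some element of $F^{\times}$ is independent of $x$.

\subsection{Regular pairs}

Let $y \in F^{\times}$ and let $w$ be a valuation of $\Omega$.
We say that $(y,w)$ is \emph{regular} if
\[ w(\psi(y)) \neq 0 \quad \text{and} \quad \psi(1+y) \approx 1. \]
In this case $\psi(1+y)$ contains a unique principal unit $1+\epsilon$, and $\epsilon$ is a nonzero element of $E_{y}$.
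By Fact~\ref{fact:valuations}(3), we have
\[ [\epsilon] \approx \psi(y)^{r}, \qquad r = w(\epsilon)/w(\psi(y)) \in \Qbb^{\times}. \]
We call $r$ the \emph{exponent} of $(y,w)$.
Regularity and the exponent depend only on the restriction of $w$ to $E_{y}$.

Given independent $x,y \in F^{\times}$, we will use the notation
\[ X := \psi(x), \quad X' := \psi(1+x), \quad Y := \psi(y), \]
\[ y_{1} := y, \quad y_{2} := \frac{xy}{1+y}, \quad y_{3} := (1+x)y. \]
Identity~\eqref{equation:identity} then gives
\begin{equation}\label{equation:product}
  \psi(1+y_{1}) \cdot \psi(1+y_{2}) = \psi(1+y_{3}).
\end{equation}
We begin by comparing the leading terms of the two sides.

\begin{lemma}\label{lemma:leading}
  Let $x,y$ be independent, and let $w$ be trivial on $E_{x}$, with $w(Y) \neq 0$ and $w(\psi(1+y)) \neq w(Y)$.
  Then all three $w(\psi(y_{i}))$ are nonzero, and $\psi(1+y_{i}) \approx \psi(y_{i})^{a_{i}}$ for rational numbers $a_{i}$ satisfying
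  \[ a_{1} + (1-a_{1}) \cdot a_{2} = a_{3}, \qquad X^{a_{2}} = (X')^{a_{3}}. \]
\end{lemma}
\begin{proof}
  By (A2) and Fact~\ref{fact:valuations}(3), we have $\psi(1+y) \approx Y^{a_{1}}$ with $a_{1} \neq 1$.
  So $\psi(y_{2}) \approx X Y^{1-a_{1}}$ and $\psi(y_{3}) = X'Y$ have nonzero values, and $a_{2},a_{3}$ exist for the same reason as $a_{1}$.
  Now~\eqref{equation:product} reads
  \[ X^{a_{2}} \cdot Y^{a_{1} + (1-a_{1})a_{2}} \approx (X')^{a_{3}} \cdot Y^{a_{3}}. \]
  Taking values gives the first equation.
  Cancelling $Y^{a_{3}}$ and using Fact~\ref{fact:valuations}(2) gives the second.
\end{proof}

\begin{lemma}\label{lemma:regular_exists}
  There exists a regular pair.
\end{lemma}
\begin{proof}
  Take $x$ as in (A4), $y$ independent of $x$, and $w$ trivial on $E_{x}$ with $w(Y) = 1$.
  If $w(\psi(1+y)) = 1$, then $\psi(1+y^{-1}) = \psi(1+y)/Y \approx 1$ by Fact~\ref{fact:valuations}(3), so $(y^{-1},w)$ is regular.
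  Otherwise Lemma~\ref{lemma:leading} applies.
  By the choice of $x$, its second equation forces $a_{3} = a_{2} = 0$.
  The first then gives $a_{1} = 0$, so $(y,w)$ is regular.
\end{proof}

\subsection{Detecting collinearity}

Next we compare the terms of first order in~\eqref{equation:product}.

\begin{lemma}\label{lemma:first_order}
  Let $(y,w)$ be regular of exponent $r$, and let $x$ be independent of $y$.
  Then $1$, $\psi(x)^{r}$, $\psi(1+x)^{r}$ are collinear, and $(1+x)y$ also belongs to a regular pair of exponent $r$.
\end{lemma}
\begin{proof}
  By Fact~\ref{fact:valuations}(1), we may assume that $w$ is trivial on $E_{x}$, without changing it on $E_{y}$.
  Lemma~\ref{lemma:leading} applies with $a_{1} = 0$.
  It gives $a_{2} = a_{3}$, and both vanish because $X \neq X'$.
  So each $(y_{i},w)$ is regular.
  Let $r_{i}$ be its exponent and $1+\epsilon_{i}$ the principal unit in $\psi(1+y_{i})$.
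  With $(A_{1},A_{2},A_{3}) := (1,X,X')$, we have $\psi(y_{i}) \approx A_{i} Y$, hence
  \[ [\epsilon_{i}] \approx A_{i}^{r_{i}} \cdot Y^{r_{i}}, \qquad w(\epsilon_{i}) = r_{i} \cdot w(Y) > 0. \]
  By~\eqref{equation:product}, the principal units $(1+\epsilon_{1})(1+\epsilon_{2})$ and $1+\epsilon_{3}$ lie in the same coset.
  They are therefore equal:
  \begin{equation}\label{equation:epsilon}
    \epsilon_{1} + \epsilon_{2} + \epsilon_{1}\epsilon_{2} = \epsilon_{3}.
  \end{equation}

  Let $J$ be the set of indices $i$ for which $w(\epsilon_{i})$ is minimal.
  The $r_{i}$ with $i \in J$ have a common value $s \neq 0$.
  Choose $m \in Y^{s}$.
  For $i \in J$, the quotient $\epsilon_{i}/m$ has the same residue as some $\alpha_{i} \in A_{i}^{s} \subset E_{x}$.
  For $i \notin J$ it has residue $0$, and we put $\alpha_{i} := 0$.
  The residue of $\epsilon_{1}\epsilon_{2}/m$ is also $0$.
  Dividing~\eqref{equation:epsilon} by $m$ and using Fact~\ref{fact:valuations}(2), we obtain
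  \[ \alpha_{1} + \alpha_{2} = \alpha_{3} \quad \text{in } E_{x}. \]
  The three points $A_{i}^{s}$ are distinct, so this relation cannot have exactly one or two nonzero terms.
  Thus $J = \{1,2,3\}$.
  It follows that $r_{3} = s = r_{1} = r$, and that the points $A_{i}^{r}$ are collinear.
\end{proof}

\begin{proposition}\label{proposition:collinear}
  There exists $r \in \Qbb^{\times}$ such that $1$, $\psi(x)^{r}$, $\psi(1+x)^{r}$ are collinear for all $x \in F \smin F_{0}$.
\end{proposition}
\begin{proof}
  By Lemma~\ref{lemma:regular_exists}, there is a regular pair $(y,w)$, say of exponent $r$.
  Choose $x_{0}$ independent of $y$.
  Then $y' := (1+x_{0})y$ is independent of $y$, and it belongs to a regular pair of exponent $r$ by Lemma~\ref{lemma:first_order}.
  Since $E_{y} \neq E_{y'}$, every $x \in F \smin F_{0}$ is independent of $y$ or of $y'$.
  Apply Lemma~\ref{lemma:first_order} once more.
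\end{proof}

\section{Recovering addition}

Theorem~\ref{theorem:rigidity} follows from Proposition~\ref{proposition:collinear} and the next proposition, applied to $\theta = \psi^{r}$.
This is a form of the fundamental theorem of projective geometry, of the kind used in~\cite{BT,CP}.
We include a proof, since $\theta$ need not map lines \emph{onto} lines.

\begin{proposition}\label{proposition:lifting}
  Let $F_{0}$ be a proper subfield of $F$, and let $\theta : F^{\times} \to \Pbb$ be a homomorphism with kernel $F_{0}^{\times}$.
  Assume that $1$, $\theta(x)$, $\theta(1+x)$ are collinear for all $x \in F \smin F_{0}$.
  Then there is a unique field embedding $\Phi : F \to \Omega$ with $[\Phi(x)] = \theta(x)$ for all $x \in F^{\times}$.
\end{proposition}
\begin{proof}
  Since $\theta$ is multiplicative and $\theta(-1) = 1$, the point $\theta(a-b)$ lies on the line through $\theta(a)$ and $\theta(b)$ whenever these are distinct.
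  For $x \in F \smin F_{0}$, the points $1$, $\theta(x)$, $\theta(1-x)$ are distinct and collinear.
  So there is a unique $f(x) \in \Omega$ with
  \[ f(x) \in \theta(x), \qquad 1 - f(x) \in \theta(1-x). \]
  By symmetry, $f(1-x) = 1-f(x)$.
  Any $\Phi$ as in the statement agrees with $f$ on $F \smin F_{0}$.
  This set generates $F$, so $\Phi$ is unique.

  We claim that
  \begin{equation}\label{equation:multiplicative}
    f(xy) = f(x) f(y) \quad \text{if $\theta(x)^{-1}$, $1$, $\theta(y)$ are not collinear.}
  \end{equation}
  Put $z := xy$.
  The points $1$, $\theta(x)$, $\theta(z)$ are not collinear, so $x,y,z \notin F_{0}$ and $1,f(x),f(z)$ are linearly independent over $C$.
  As $x - z = (1-z)-(1-x)$, the coset $\theta(x-z)$ is contained in
  \[ \bigl(C f(x) + C f(z)\bigr) \cap \bigl(C(1-f(x)) + C(1-f(z))\bigr) = C \cdot (f(x)-f(z)). \]
  Dividing by $f(x)$ gives $1 - f(z)/f(x) \in \theta(1-y)$.
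  Since also $f(z)/f(x) \in \theta(y)$, the claim follows.

  Choose $t \in F \smin F_{0}$ and a valuation $w$ with $w(\theta(t)) = 1$.
  The semigroup
  \[ S := \{x \in F^{\times} \ | \ w(\theta(x)) > 0\} \]
  has $F^{\times}$ as its group of fractions.
  Elements of $\Omega^{\times}$ with distinct values are linearly independent over $C$, so~\eqref{equation:multiplicative} applies to all $x,y \in S$.
  Hence $f|_{S}$ extends to a homomorphism $\Phi : F^{\times} \to \Omega^{\times}$, which lifts $\theta$.
  Now let $x \in F \smin F_{0}$.
  At most two of the points $\theta(t^{n})$ lie on the line through $\theta(x)^{-1}$ and $1$, and $xt^{n} \in S$ for large $n$.
  So~\eqref{equation:multiplicative} gives $f(x) = f(xt^{n})/f(t^{n}) = \Phi(x)$ for large $n$.

  Put $\Phi(0) := 0$, and let $a,b \in F^{\times}$.
  If $a/b \notin F_{0}$, then $x := a/(a+b)$ is not in $F_{0}$, and $f(x) + f(1-x) = 1$ becomes $\Phi(a) + \Phi(b) = \Phi(a+b)$.
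  If $a/b \in F_{0}$, choose $c \in F \smin F_{0} a$.
  The previous case gives
  \[ \Phi(a+b) + \Phi(c) = \Phi(a+b+c) = \Phi(a) + \Phi(b+c) = \Phi(a) + \Phi(b) + \Phi(c), \]
  the first equality being trivial if $a+b = 0$.
  Thus $\Phi$ is additive.
\end{proof}

\section{Main results}

In the next two lemmas, $K|k$ is a relatively algebraically closed extension with $K \neq k$, and $\Omega$, $C$, $\pi$ are as in \S\ref{subsection:symbols}.
The first lemma locates the image of the embedding from Theorem~\ref{theorem:rigidity}.
The second will give both surjectivity and uniqueness.

\begin{lemma}\label{lemma:descent}
  In Theorem~\ref{theorem:rigidity}, suppose that $\psi$ takes values in $\pi(\Kcal_{K|k})$.
  Then $\Phi(F) \subset K^{i}$ and $\Phi^{-1}(k^{i}) = F_{0}$.
\end{lemma}
\begin{proof}
  Every $\sigma \in \Aut(\Omega|K)$ preserves $C$, so it acts on $\Pbb$.
  It fixes $\pi(\Kcal_{K|k})$ pointwise, because roots are unique in $\Pbb$.
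  The uniqueness of $\Phi$ gives $\sigma \circ \Phi = \Phi$, hence $\Phi(F) \subset K^{i}$.
  Finally, $\Phi^{-1}(C) = F_{0}$ and $C \cap K^{i} = k^{i}$.
\end{proof}

\begin{lemma}\label{lemma:frobenius}
  Let $s \in \Qbb^{\times}$, and let $\alpha$ be a field endomorphism of $K^{i}$ with $[\alpha(x)] = [x]^{s}$ for all $x \neq 0$.
  Then $\alpha$ is a power of Frobenius.
\end{lemma}
\begin{proof}
  After composing with a power of Frobenius, we may assume that $s = m/n$ for integers $m,n$ which are nonzero in $K$.
  Let $x \in K^{i} \smin k^{i}$ and $y := \alpha(x)$.
  Both $y^{n}/x^{m}$ and $(1+y)^{n}/(1+x)^{m}$ lie in $C^{\times}$.
  In particular $y$ is separable over $C(x)$, so $d/dx$ extends to $C(x,y)$.
  Taking logarithmic derivatives, we find
  \[ \frac{n y'}{y} = \frac{m}{x}, \qquad \frac{n y'}{1+y} = \frac{m}{1+x}. \]
  The quotient of these equations is $(1+y)/y = (1+x)/x$, so $y = x$.
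  Such elements $x$ generate $K^{i}$, so $\alpha$ is the identity.
\end{proof}

\subsection{The relative case}

\begin{theorem}\label{theorem:relative}
  Let $K|k$ and $L|l$ be relatively algebraically closed extensions with $\trdeg(K|k) \geq 2$, and let $\phi_{*} : \Kcal_{*}(K|k) \to \Kcal_{*}(L|l)$ be an isomorphism of $\Qbb$-algebras.
  Then, for some $r \in \Qbb^{\times}$, the map $r \cdot \phi_{1}$ is induced by a field isomorphism $\Phi : K^{i} \to L^{i}$ with $\Phi(k^{i}) = l^{i}$.
  Any two such isomorphisms $\Phi$ differ by a power of Frobenius.
\end{theorem}
\begin{proof}
  Nothing is assumed about the size of $L$, so we start with the inverse of $\phi_{*}$.
  Define $\psi : L^{\times} \to \Pbb$ by $\psi(x) := \pi(\phi_{1}^{-1}(x))$.
  We check that it is admissible.
  Its kernel is $l^{\times}$, which gives (A1).
  Lemma~\ref{lemma:symbols}(2) and the relation $\{x,1+x\} = 0$ give (A2).
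  If (A3) failed, the image of $\psi$ would lie in a single $E_{X}^{\times}/C^{\times}$.
  So would its $\Qbb$-span $\pi(\Kcal_{K|k})$, contrary to $\trdeg(K|k) \geq 2$.
  Finally, any $x \in L \smin l$ is transcendental over $l$, so $x$ and $1+x$ are multiplicatively independent modulo $l^{\times}$.
  This gives (A4).

  Theorem~\ref{theorem:rigidity} and Lemma~\ref{lemma:descent} provide an embedding $L \to K^{i}$.
  Its extension $\Psi : L^{i} \to K^{i}$ maps $l^{i}$ into $k^{i}$, and induces $r' \cdot \phi_{1}^{-1}$ for some $r' \in \Qbb^{\times}$.
  By (A3), $\Psi(L)$ contains two elements which are algebraically independent over $k^{i}$.
  Hence $\trdeg(L|l) \geq 2$.

  We may therefore exchange the two fields.
  This provides $\Phi : K^{i} \to L^{i}$, which maps $k^{i}$ into $l^{i}$ and induces $r \cdot \phi_{1}$ for some $r \in \Qbb^{\times}$.
  Both $\Psi \circ \Phi$ and $\Phi \circ \Psi$ induce multiplication by $rr'$, so they are powers of Frobenius by Lemma~\ref{lemma:frobenius}.
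  Thus $\Phi$ is bijective and $\Phi(k^{i}) = l^{i}$.
  If $\Phi'$ is another such isomorphism, Lemma~\ref{lemma:frobenius} applies to $\Phi^{-1} \circ \Phi'$.
\end{proof}

\subsection{The absolute case}

\begin{theorem}\label{theorem:absolute}
  Let $K$ and $L$ be fields, and let $k \subset K$ and $l \subset L$ be the subfields of elements algebraic over the prime field.
  Assume that $\trdeg(K|k) \geq 2$, and let $\phi_{*} : \Kcal_{*}(K) \to \Kcal_{*}(L)$ be an isomorphism of $\Qbb$-algebras.
  \begin{enumerate}
    \item The map $\phi_{*}$ descends to an isomorphism $\bar\phi_{*} : \Kcal_{*}(K|k) \to \Kcal_{*}(L|l)$.
    \item For some $r \in \Qbb^{\times}$, the map $r \cdot \bar\phi_{1}$ is induced by a field isomorphism $\Phi : K^{i} \to L^{i}$. Any two such isomorphisms differ by a power of Frobenius.
    \item For such $r$ and $\Phi$, the map $\Kcal_{K} \to \Kcal_{L}$ induced by $\Phi$ is $r \cdot \phi_{1}$.
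  \end{enumerate}
\end{theorem}

Here we do not know in advance that $\phi_{1}$ respects the constants.
We will read this off from the field embedding, which is why (A1) allows an arbitrary subfield.
The verification of (A1) below adapts the observation from~\cite{Topaz} that Milnor-closed subspaces give rise to subfields.

\begin{lemma}\label{lemma:absolute_admissible}
  In the setting of Theorem~\ref{theorem:absolute}, the map $\psi : L^{\times} \to \Pbb = \bar K^{\times}/\bar k^{\times}$ given by $\psi(x) := \pi(\phi_{1}^{-1}(x))$ is admissible.
\end{lemma}
\begin{proof}
  Property (A3) holds as in the relative case.
  If $x \in L^{\times}$ is not a root of unity, then $\phi_{1}^{-1}(x) \neq 0$, so Lemma~\ref{lemma:symbols}(2) gives
  \begin{equation}\label{equation:dependence}
    \psi(1+x) \subset E_{\psi(x)}.
  \end{equation}
  This applies to every $x$ outside $\ker\psi$, so (A2) will follow from (A1).

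  \emph{Proof of} (A1).
  The group $\ker\psi$ contains $-1$, so it suffices to show that it contains $1+x$ for every $x \in \ker\psi$ other than $-1$.
  By~\eqref{equation:dependence}, we need only treat a root of unity $x = \zeta \neq -1$.
  In positive characteristic, $1+\zeta$ is again a root of unity, and we are done.

  Assume that $L$ has characteristic zero, and let $t \in L^{\times}$ satisfy $\psi(t) \neq 1$.
  Put $u := (\zeta - t)/(1+t)$, so that $1+\zeta = (1+t)(1+u)$.
  If $u$ is a root of unity, then $t = (\zeta-u)/(1+u)$ lies in the subfield of $L$ generated by all its roots of unity.
  The automorphism of that subfield which inverts the roots of unity then sends $t$ to $-t/\zeta$.
  This cannot happen for both $t$ and $t^{2}$, since $(-t/\zeta)^{2} \neq -t^{2}/\zeta$.
  Replacing $t$ by $t^{2}$ does not change $E_{\psi(t)}$, so we may assume that $u$ is not a root of unity.
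  Applying~\eqref{equation:dependence} to $t$ and $-t/\zeta$, and then to $u$, we see that $E_{\psi(t)}$ contains $\psi(1+t)$, $\psi(u)$ and $\psi(1+u)$.
  Hence it contains $\psi(1+\zeta)$.
  By (A3), the fields $E_{\psi(t)}$ intersect in $C$ as $t$ varies, so $\psi(1+\zeta) = 1$.

  \emph{Proof of} (A4).
  Write $\ker\psi = L_{0}^{\times}$ and pick $x \in L \smin L_{0}$.
  We may assume that $v(x) > 0$ for some discrete valuation $v$ of the subfield generated by $x$.
  This is clear if $x \notin l$.
  If $x \in l$, then $x$ is an algebraic number, as it is not a root of unity.
  In that case take $v$ above $2$, and multiply $x$ by a large power of $2 \in L_{0}$.

  Now $v(1+x) = 0$, and $1+x \notin L_{0}$ is not a root of unity.
  So $x$ and $1+x$ are linearly independent in $\Kcal_{L}$.
  Let $a$ and $b$ be their respective images under $\phi_{1}^{-1}$.
  If $\psi(1+x) = \psi(x)^{m}$, then $c := b - m \cdot a$ satisfies $c \neq 0$, $\pi(c) = 1$ and $\{c,a\} = 0$.
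  Lemma~\ref{lemma:symbols}(2) gives $\psi(x) = \pi(a) = 1$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem:absolute}]
  Let $\psi$ be as in Lemma~\ref{lemma:absolute_admissible}, with kernel $L_{0}^{\times}$.
  By Theorem~\ref{theorem:rigidity} and Lemma~\ref{lemma:descent}, $L_{0}$ is the preimage of $k^{i}$ under a field embedding $L \to K^{i}$.
  Since $k^{i}$ consists of the elements of $K^{i}$ which are algebraic over the prime field, we get $L_{0} = l$.
  This says that $\phi_{1}(\Kcal_{k}) = \Kcal_{l}$, which proves (1).
  Part (2) is then Theorem~\ref{theorem:relative}.

  For (3), note that $\chi := r \cdot \phi_{1} - \Phi$ maps $\Kcal_{K}$ to $\Kcal_{l}$.
  Let $x \in K \smin k$, and choose a valuation $w$ of $\bar L$, trivial on $\bar l$, with $w(\Phi(x)) = 1$.
  Lemma~\ref{lemma:symbols}(1), applied in $\Kcal_{L^{i}}$ to $a = r \cdot \phi_{1}(1+x)$ and $b = r \cdot \phi_{1}(x)$, shows that $a \in \Ucal_{w}^{1}$.
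  Since $\Phi(1+x)$ is a principal unit, we obtain $\chi(1+x) \in \Kcal_{l} \cap \Ucal_{w}^{1} = 0$.
  The elements $1+x$ with $x \in K \smin k$ generate $K^{\times}$, so $\chi = 0$.
\end{proof}

This completes the proof of the Main Theorem.

\subsection{The finitely-generated case}

For function fields, the integral Milnor K-ring removes the inseparable ambiguity.
In~\cite{Topaz} this is deduced from the main theorem of~\cite{CP}.
It also follows from the results above.

\begin{corollary}\label{corollary:fg}
  Let $K|k$ and $L|l$ be finitely-generated regular extensions of perfect fields, with $\trdeg(K|k) \geq 2$.
  For every graded isomorphism $\phi_{*} : \KM_{*}(K|k) \to \KM_{*}(L|l)$, where $\KM_{*}(K|k) := \KM_{*}(K)/\langle k^{\times} \rangle$, one of $\pm\phi_{1}$ is induced by a field isomorphism $K \to L$ which maps $k$ onto $l$.
\end{corollary}
\begin{proof}
  Take $r$ and $\Phi$ from Theorem~\ref{theorem:relative}, and let $p$ be the characteristic exponent.
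  The nonzero group $\Lambda := L^{\times}/l^{\times}$ is free abelian, as it embeds in the divisor group of a normal projective model.
  Both $\phi_{1}$ and $r \cdot \phi_{1}$ map $(K^{i})^{\times}/k^{\times}$ onto $(L^{i})^{\times}/l^{\times} = \Lambda[1/p]$.
  Hence $r$ is a unit of $\Zbb[1/p]$.
  After composing $\Phi$ with a power of Frobenius, we have $r = \pm 1$.
  Then $\Phi(K^{\times})/l^{\times} = \Lambda$, so $\Phi(K) = L$.
\end{proof}

In particular, let $K$ and $L$ be finitely-generated fields, with $K$ of absolute transcendence degree at least $2$.
By Theorem~\ref{theorem:absolute}(1), a graded isomorphism $\KM_{*}(K) \cong \KM_{*}(L)$ maps $k^{\times}$ onto $l^{\times}$.
Corollary~\ref{corollary:fg} then shows that $K \cong L$.

\end{document}
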